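\documentclass[12pt]{article}

\usepackage{amsmath, amssymb}
\allowdisplaybreaks[1]

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{emp}[dfn]{Example}

\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\KdV}{{\rm KdV}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
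\DeclareMathOperator{\res}{res}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}
\newenvironment{prfn}[1]{\noindent {\it Proof of #1} \ }{\hfill $\Box$\medskip}

\begin{document}
\title{On the classification of integrable hierarchies and of their tau-structures without the semisimplicity assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify integrable hierarchies with invertible dispersion, allowing arbitrary Jordan blocks in the
dispersionless limit. They correspond to formal curves, possibly singular or non-reduced, equipped with a kernel,
and they all have a zero-curvature representation. A tau-structure forces the curve to be a product.
We deduce that the principal hierarchy of an arbitrary Frobenius manifold has a deformation with invertible
dispersion and a tau-structure if and only if the manifold has an $R$-matrix in the sense of Givental,
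and we determine all such deformations.
\end{abstract}

\section{Introduction}\label{Sect1}
Every Frobenius manifold carries an integrable hierarchy of hydrodynamic type, its principal hierarchy~\cite{Du}.
The programme of Dubrovin and Zhang~\cite{DZ} asks for the dispersive deformations of this hierarchy,
and it has been developed under the assumption of semisimplicity.
For a semisimple Frobenius manifold with partition function~$Z$, Liu, Rossi, Yang and Zhang~\cite{LRYZ} proved that
$e^{L}Z$ defines a deformation with a tau-structure whenever the quadratic differential operator~$L$ annihilates~$Z$ in genus zero.
They conjectured that in dimension one there are no other such deformations.

Two general questions lie behind this. Which Frobenius manifolds have dispersive deformations at all?
Are all the deformations produced by quadratic operators? We answer both for arbitrary Frobenius manifolds,
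in the class of deformations whose dispersion is invertible. The answers come from a classification of integrable
hierarchies that requires neither a Frobenius manifold nor a hamiltonian structure.

Let $A$ be a commutative associative algebra over~$\CC$ with basis $e_1=1,e_2,\dots,e_n$. It may have nilpotents.
Put $u=u^\al e_\al$ and $u_j=\p_x^ju$, with summation over repeated Greek indices.
We work in the formal neighbourhood of $u=0$.

\begin{dfn}\label{def-hier}
An {\rm integrable hierarchy over~$A$} is a family of pairwise commuting equations
\beq\label{hier}
\frac{\p u}{\p t^{\al,m}}=\Bigl(\frac{e_\al u^m}{m!}+C_{\al,m}(u)\Bigr)u_1+\sum_{g\ge1}\e^{2g}K^{[g]}_{\al,m}(u,u_1,\dots),\quad m\ge0,
\eeq
with $\p/\p t^{1,0}=\p_x$. Here $C_{\al,m}(u)=O(u^{m+1})$ is a matrix of power series, and $K^{[g]}_{\al,m}$ is an
$A$-valued differential polynomial with coefficients in $\CC[[u]]$, each term of which contains $2g+1$ derivatives.
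\end{dfn}

At $u=0$ the coefficient of $\e^2u_3$ in the flow $t^{1,1}$ is multiplication by $H/12$ for some $H\in A$
(Lemma~\ref{lem-lead}). We call $H$ the {\it dispersion}, and we call the hierarchy {\it nondegenerate} if $H$ is invertible.

The basic example is the hierarchy $\KdV_H$ (cf.~\cite{SZ}). To get it, take the hierarchy of
$u_t=uu_1+\frac{\e^2}{12}u_3$, let $u$ take values in~$A$, replace $\e^2$ by $\e^2H$, and multiply the $m$-th flow by~$e_\al$.
Also, near any point~$p$ of any Frobenius manifold~$M$, an integrable deformation of the principal hierarchy
in even powers of~$\e$ has the form~\eqref{hier} with $A=T_pM$ (see Section~\ref{section6}).

A {\it Miura transformation} is a substitution $u\mapsto\sum_{g\ge0}\e^{2g}F^{[g]}$, where $F^{[0]}=u+O(u^2)$ and each term of $F^{[g]}$
contains $2g$ derivatives. A nondegenerate hierarchy can be brought to the case $H=1$ by rescaling $u$ and the times.

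A {\it curve over~$A$} is a commutative associative $\CC[[\la]]$-algebra structure $B$ on $A[[\la]]$, with unit~$1$,
which reduces to~$A$ at $\la=0$. If $H=1$, the linear parts of the flows~\eqref{hier} are the operators $\p_x b$,
where $b$ runs through such an algebra and $\la$ acts as $\p_x^2$ (Lemma~\ref{lem-curve}).
We call $B$ the {\it dispersion curve} of the hierarchy. After a linear change of the times that preserves~$x$,
we can label the flows by their linear parts.

\begin{thm}\label{thm1}
{\rm (a)} For every curve $B$ over~$A$ and every constant matrix $Q=(Q^{\al,m}_{\beta,m'})$ there is an integrable
hierarchy $\KdV(B,Q)$ over~$A$ with $H=1$ and dispersion curve~$B$. It has a zero-curvature representation with values in
$sl_2(B)$, and it is the reciprocal transform of $\KdV(B,0)$ with matrix~$Q$.

{\rm (b)} Let an integrable hierarchy over~$A$ have $H=1$ and dispersion curve~$B$, and label its flows by their linear parts.
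Then it is taken to $\KdV(B,Q)$ by a Miura transformation. The matrix $Q$ and the transformation are unique.
\end{thm}
The construction is in Section~\ref{section3} and the proof is completed in Section~\ref{section4}.
For semisimple $A$ the curve is a union of $n$ discs. In general it can be ramified, singular or non-reduced.

Following~\cite{LRYZ}, a {\it tau-structure} for~\eqref{hier} is a symmetric array
$\Omega_{IJ}=\sum_{g\ge0}\e^{2g}\Omega_{IJ}^{[g]}$, indexed by pairs $I=(\al,m)$, $J=(\beta,m')$, such that
\[
\frac{\p\Omega_{IJ}}{\p t^{J'}}=\frac{\p\Omega_{IJ'}}{\p t^{J}},\qquad \Omega_{1,0;\al,0}=\eta_{\al\beta}u^\beta
\]
for an invertible constant matrix~$\eta$. Each term of $\Omega^{[g]}_{IJ}$ contains $2g$ derivatives, and we normalize
$\Omega_{IJ}$ to vanish at $u=0$. A {\it normal Miura transformation} adds $\e^2\p_{t^I}\p_{t^J}F$ to $\Omega_{IJ}$,
for a series $F$ of the same type, and changes $u$ accordingly.

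We will see that $\eta(a,b)=\ell(ab)$ for a linear form $\ell$, so that $A$ is a Frobenius algebra.
Givental's symplectic space~\cite{G1} is
\[
\HH=A((z)),\qquad \varpi(f,g)={\rm Res}_{z=0}\,\ell\bigl(f(-z)g(z)\bigr)dz .
\]
An operator on $\HH$ has {\it degree}~$m$ if it maps $Az^s$ to $Az^{s+m}$ for all~$s$.
Let $\GG$ be the group of symplectic operators $U=1+U_1+U_2+\cdots$ with $U_m$ of degree~$m$.
They need not commute with~$z$. The group $\GG$ acts on hierarchies with a tau-structure, by linear transformations of
the times and the first derivatives of $\e^2\log\tau$ (see Section~\ref{section5}).

\begin{thm}\label{thm2}
Let a nondegenerate integrable hierarchy over~$A$, with dispersion~$H$, have a tau-structure.
Then its dispersion curve is isomorphic to the product $A[[\la]]$. Moreover, there is a unique $U\in\GG$ with $U(1)=1$ such that the
hierarchy is equivalent to $U\cdot\KdV_H$ under a normal Miura transformation.
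\end{thm}
The proof is in Section~\ref{section5}.

Now let $M$ be a Frobenius manifold, let $v$ be flat coordinates centred at $p\in M$, and let $A=T_pM$.
The Euler vector field plays no role.

\begin{dfn}\label{def-R}
We say that $M$ {\rm has an $R$-matrix at~$p$} if there are a formal change of coordinates $v=u+O(u^2)$ and a series
$\Psi\in\End(A)[[u,z]]$ such that
\[
z\,d(\Psi e^{u/z})=dv\cdot\Psi e^{u/z},\qquad \Psi(u;-z)^\dagger\Psi(u;z)=1,\qquad \Psi(0;0)=1 .
\]
The dot is the product on $M$, the exponential is taken in~$A$, and $\dagger$ is the adjoint for the metric. We put $R(z)=\Psi(0;z)$.
\end{dfn}
At a semisimple point such a $\Psi$ always exists~\cite{Du,G1}.
Denote by $\fg_A$ the Lie algebra of the infinitesimally symplectic operators of the form
\beq\label{micro}
\sum_{r\ge0,\ j\ge-1}(z^2\p_z)^r z^j\Delta_{r,j}
\eeq
whose terms have positive degree. Here $\Delta_{r,j}\in\End(A)$ is a differential operator on~$A$ of order at most $j+1$.
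This means that it is killed by any $j+2$ successive commutators with multiplication operators.

\begin{thm}\label{thm3}
Let $M$ be any Frobenius manifold and let $p\in M$.

{\rm (a)} The principal hierarchy of~$M$ has a nondegenerate integrable deformation with a tau-structure at~$p$ if and only if $M$ has an $R$-matrix at~$p$.

{\rm (b)} In this case every invertible $H\in A$ occurs. Up to normal Miura transformations, the deformations with dispersion~$H$ are the hierarchies
\[
Re^{Y}\cdot\KdV_H,\qquad Y\in\fg_A .
\]
Their equivalence classes form a principal homogeneous space for the group $\exp\{Y\in\fg_A\mid Y(1)=0\}$.
\end{thm}
The operators $RYR^{-1}$ are classical counterparts of the operators $L$ of~\cite{LRYZ}. So part~(b) is a converse to the
construction of that paper, in every dimension and without semisimplicity. Part~(a) gives strong obstructions.

\begin{cor}\label{cor1}
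Suppose that the principal hierarchy of~$M$ has a nondegenerate integrable deformation with a tau-structure at~$p$.
\begin{itemize}
\item[{\rm a)}] The multiplication on~$M$ has constant structure constants in suitable formal coordinates at~$p$.
In particular, if $M$ is generically semisimple, then $p$ is a semisimple point.
\item[{\rm b)}] If $T_pM$ is a local algebra, then the second derivatives of the potential of~$M$ are algebraic functions of the flat coordinates.
\end{itemize}
\end{cor}

For $n=1$ we obtain the universality conjecture~\cite[Conjecture~5.7]{LRYZ} at nonzero dispersion.

\begin{cor}\label{cor2}
Every integrable deformation of the Riemann--Hopf hierarchy with $H=1$ and a tau-structure is equivalent, under a normal Miura
transformation, to the Virasoro-like hierarchy of~\cite{LRYZ} for exactly one choice of the parameters $a_{i,2j}$.
\end{cor}
Theorem~\ref{thm3} and its corollaries are proved in Section~\ref{section6}.

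Let us compare these results with earlier work. The scalar problem was studied in~\cite{LZ,ALM,DLYZ,BR}.
Yang and Zagier~\cite{YZ} classified the scalar bihamiltonian hierarchies with a tau-structure.
Hern\'andez Iglesias~\cite{HI} recently treated the scalar tau-symmetric hamiltonian hierarchies with nonzero dispersion.
As in~\cite{HI}, we regard KdV as the leading term for a weight filtration and compute with symbols~\cite{GD,SW}.
For $n>1$, semisimple bihamiltonian structures are classified by their central invariants (see~\cite{CPS}).
For non-semisimple structures we know only of results at low order in~$\e$, such as~\cite{DLS}.

Theorem~\ref{thm2} is an analogue for PDEs of Teleman's theorem~\cite{T} and of its compact-type version by Borot, Ragni and Rossi~\cite{BRR},
where the invertibility of a genus one vector also replaces semisimplicity. Those theorems start from cohomology classes on moduli spaces of curves,
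whereas we start from commuting flows. We do not treat degenerate dispersion (see Remark~\ref{rmk-deg}).

\smallskip

\noindent {\bf Organization of the paper.}
Section~\ref{section2} sets up weights, symbols and conservation laws.
Section~\ref{section3} constructs the hierarchy of a curve.
Sections~\ref{section4} and~\ref{section5} contain the proofs of Theorems~\ref{thm1} and~\ref{thm2}.
Section~\ref{section6} deals with Frobenius manifolds and gives examples.

\section{Review of the KdV hierarchy over an algebra}\label{section2}
In this section we fix the notation and determine the conservation laws of KdV over~$A$.

We set $\e^2=12$. Nothing is lost, since the power of $\e$ is recovered by counting derivatives.
Give $u^\al_j$ the {\it weight} $j+2$. Let $\cA$ be the completion of $\CC[u^\al_j]$ with respect to the weight, and let $\fm$ be its maximal ideal.
The {\it length} of a monomial is the number of its factors. The flows~\eqref{hier} are derivations of~$\cA$ with components of odd weights only.
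By an {\it automorphism} we always mean the exponential of a derivation with components of positive even weights.

The {\it symbol} of an element of length~$N$ is found by substituting $u=\sum_{i=1}^Nv_ie^{k_ix}$ and taking the part linear in each~$v_i$.
It is a multilinear form in $v_1,\dots,v_N\in A$, polynomial in $k_1,\dots,k_N$, and symmetric in the pairs $(v_i,k_i)$.
Every such form is a symbol. An evolutionary field, that is, a derivation commuting with $\p_x$, has the $A$-valued symbols of its value on~$u$.
For a field of weight~$d$ the symbol in length~$N$ has degree $d-2(N-1)$.

For a matrix $f(k)$, let $f_{(i)}$ act on symbols by $v_i\mapsto f(k_i)v_i$. The linear field $f(\p_x)u$ acts on symbols of functions by
$f_{[N]}=\sum_{i=1}^Nf_{(i)}$. Its commutator with an evolutionary field acts on symbols by
\[
\delta_f=f_{[N]}-f(k_1+\dots+k_N),
\]
where the last term acts on the value of the symbol. We use the following elementary fact.
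If all odd power sums of $N$ numbers vanish, then the nonzero ones cancel in pairs. Hence
\beq\label{pairs}
\dim\Bigl\{k\in\CC^N \Bigm| \sum_ik_i^{2j+1}=0\ \text{ for all } j\ge0\Bigr\}=[N/2].
\eeq

The scalar KdV hierarchy has a tau-structure $\Omega_{pq}$, homogeneous of weight $2(p+q+1)$ (see e.g.~\cite{DZ}). It satisfies
\[
\Omega_{00}=u,\qquad \Omega_{01}=\frac{u^2}2+u_2,\qquad \Omega_{pq}\big|_{u_1=u_2=\dots=0}=\frac{u^{p+q+1}}{p!\,q!\,(p+q+1)},
\]
and the linear part of the $p$-th flow $\p_x\Omega_{0p}$ has the symbol
\[
\chi_p(k)=\frac{3^pk^{2p+1}}{(2p+1)!!}.
\]

\begin{lem}\label{lem-lead}
In an integrable hierarchy over~$A$, the coefficient of $u_3$ in the flow $t^{1,1}$ at $u=0$ is multiplication by some $H\in A$.
If $H$ is invertible, the lowest weight component of each flow is the corresponding flow of $\KdV_H$.
\end{lem}
\begin{prf}
The lowest components of the flows $t^{\al,0}$ and $t^{1,1}$ are $e_\al u_1$ and $uu_1+Cu_3$, with $C\in\End(A)$.
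They commute, so $C$ commutes with~$A$ and is multiplication by $H=C(1)$.

Let $X\ne0$ be a homogeneous evolutionary field of odd weight commuting with these fields, and let $N$ be its least length.
The symbol of~$X$ in length~$N$ is killed by $\delta_{Hk^3}$. The eigenvalues of this operator have the form
$\sum_ih_ik_i^3-h_0(\sum_ik_i)^3$, where $h_0,\dots,h_N$ are eigenvalues of~$H$. They are nonzero for $N\ge2$, so $N=1$.
The linear part of $X$ commutes with~$A$, so it is the linear part of a flow of $\KdV_H$.
The difference of $X$ and this flow has no linear part, so it vanishes.
Thus the lowest component of the flow $t^{\al,m}$ is a flow of $\KdV_H$, with dispersionless part $au^qu_1/q!$ and $a\neq0$.
Comparison with~\eqref{hier} gives $q=m$ and $a=e_\al$.
\end{prf}

The substitution $u=Hu'$, together with the choice of $H^{-m}e_\al$ in place of $e_\al$ for the flows of index~$m$,
turns $\KdV_H$ into $\KdV_1$. Until Section~\ref{section6} we therefore take $H=1$, and we write KdV for $\KdV_1$.

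Put $\ft=kA[[k^2]]$. For $f\in\ft$ let $\p_f$ be the KdV flow with linear part $f(\p_x)u$. If $f$ is homogeneous, $\p_f$ has weight $|f|=\deg f$.
The index $I=(\al,m)$ stands for $f=e_\al\chi_m$, and the index $x$ stands for $f=k$.

A {\it system} is a family of commuting derivations $D_f$ of~$\cA$, depending linearly and continuously on $f\in\ft$, such that for homogeneous~$f$
the difference $D_f-\p_f$ has components of weights $|f|+2,|f|+4,\dots$ only.
By Lemma~\ref{lem-lead} a hierarchy is a system with $D_x=\p_x$. Conversely, a system becomes a hierarchy in the coordinates $D_x^ju$.
An automorphism that takes one hierarchy to another is a Miura transformation.

Each system has a de Rham complex. A $1$-form is a sum $\psi=\sum_I\psi_Idt^I$ with $\psi_I\in\cA$, and $dF=\sum_ID_IF\,dt^I$.
We write $\psi_f$ for the value of $\psi$ on~$D_f$. The weight of $dt^I$ is $-|I|$, and the weights in a form are bounded below.
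A {\it conservation law} is a closed $1$-form with coefficients in~$\fm$.

Let $h^I$ be conservation laws whose weights are odd and at least~$|I|$, and let $Q$ be a constant matrix. The forms
\beq\label{recip}
d\tilde t^J=dt^J+\sum_IQ^J_I\,h^I
\eeq
are a new coframe, since the inverse of the transition matrix is given by a convergent Neumann series.
They are closed, so the dual derivations $D^Q_J$ commute. We call the system $D^Q$ the {\it reciprocal transform} of~$D$ with matrix~$Q$.
It has the same de Rham complex and the same linear parts as~$D$.

Suppose that the linear part of a conservation law~$\psi$ agrees with that of $dF$ for a linear function~$F$.
We define the {\it residue} $\res\psi$ as the symbol in length two of $(\psi-dF)_x$, evaluated at $(k_1,k_2)=(k,-k)$.
It is a bilinear form on~$A$ depending on~$k$. We use it for systems in which the linear part of $D_x$ is $\p_x$.
It vanishes on exact forms, and it is unchanged by reciprocal transformations. An automorphism acts on it through its linear part.

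\begin{lem}\label{lem-cons}
For KdV over~$A$, every conservation law of even weight is exact, and so is every one of negative weight.
Modulo exact forms, a conservation law of weight $2j+1>0$ is equal to
\[
\psi^{\phi,j}_{a\chi_p}=\phi\bigl(a\,\Omega_{jp}(u)\bigr)
\]
for a unique $\phi\in A^*$. For $j\ge1$ we have
\beq\label{resKdV}
\res\psi^{\phi,j}=\frac{\chi_j'(k)}{3k^2}\,\phi(v_1v_2).
\eeq
\end{lem}
\begin{prf}
Let $j\ge1$, put $s=k_1+k_2$, and let $W_j$ be the symbol of the scalar $\Omega_{0j}$ in length two. The linear part of $\Omega_{0j}$ is $O(k^2)$ and $W_1=1$.
So $\p_{t^1}\Omega_{0j}=\p_{t^j}\Omega_{01}$ gives $(k_1^3+k_2^3)W_j\equiv\chi_j(k_1)+\chi_j(k_2)$ modulo~$s^2$.
This proves~\eqref{resKdV}. Since $\phi(u)$ is not a total derivative, the uniqueness of $\phi$ follows for all $j\geq0$.

Let $\psi$ be a homogeneous conservation law, and let $N\ge1$ be the least length occurring in it.
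In length~$N$ we have $f_{[N]}\psi_g=g_{[N]}\psi_f$. Hence $\psi_f=f_{[N]}G$ with $G=\psi_x/(k_1+\dots+k_N)$.
If $G$ is a polynomial, we raise~$N$ by subtracting an exact form. If $G$ has a pole, then all odd power sums vanish on the hyperplane
$\sum k_i=0$, and $N\le2$ by~\eqref{pairs}.

For $N=1$ a pole means that $\psi_x=\phi(u)$. For $N=2$ the form $\psi_x(k,-k)$ is killed by $a_{(1)}-a_{(2)}$ for all $a\in A$.
So it equals $\phi(v_1v_2)k^i$, and $i$ is even by symmetry. In both cases the weight is odd and positive,
and the pole is removed by subtracting a form cohomologous to some $\psi^{\phi',j}$. The degree of $G$ decreases as $N$ grows, so the process stops.
\end{prf}

\section{The hierarchy of a curve}\label{section3}
In this section we construct $\KdV(B,Q)$. We begin with the dispersion curve. Put $\la=k^2$.

\begin{lem}\label{lem-curve}
Let $\rho_f(k)$ be the symbol of the linear part of $D_f$ in a hierarchy. Then
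$B=\{\rho_f/k\mid f\in\ft\}$ is a commutative $\CC[[\la]]$-subalgebra of $\End(A)[[\la]]$.
The map $b\mapsto b(1)$ identifies it with a curve over~$A$.
\end{lem}
\begin{prf}
We have $\rho_f=f+\text{higher terms}$, so $b\mapsto b(1)$ maps $B$ onto $A[[\la]]$.
The $\CC[[\la]]$-algebra $B'$ generated by~$B$ is commutative and has the cyclic vector~$1$.
Hence $b\mapsto b(1)$ is injective on~$B'$, and $B'=B$. At $\la=0$ the elements of $B$ are the multiplication operators of~$A$.
\end{prf}

Labelling the flows by their linear parts means replacing the label $f$ by $\rho_f(1)$. This is a triangular change of times which fixes~$x$.
After it $\ft=kB$, and the linear part of $D_f$ is multiplication by~$f$ in $\cO=B\oplus kB$.

The next construction adapts the dressing method of~\cite{DS,FF} to a loop algebra whose negative part need not be a subalgebra.

\begin{prp}\label{prp-model}
For every curve $B$ over~$A$ there is a system $D^B$ with the following properties.
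\begin{itemize}
\item[{\rm a)}] The linear part of $D^B_f$ is multiplication by $f\in kB$.
\item[{\rm b)}] There is a flat connection $d-\sum_IV_Idt^I$ with values in $sl_2(B)$, whose leading term is the Lax representation of KdV over~$A$.
\item[{\rm c)}] There are conservation laws $h^I$, of odd weights at least $|I|$, whose components of weight~$|I|$ form a basis of the conservation laws of KdV modulo exact forms.
\end{itemize}
\end{prp}
\begin{prf}
Let $\fL=sl_2(B[\la^{-1}])$, $\fL_+=sl_2(B)$ and $\Lambda=E_{12}+\frac\la4E_{21}$. Put $\fh_-=\la^{-1}A[\la^{-1}]\Lambda$.
Let $\fn$ be the space of traceless lower triangular matrices with entries in $\la^{-1}A[\la^{-1}]$. Then $\fL=\fn\oplus\fh_-\oplus\fL_+$.
With $\sigma_3=E_{11}-E_{22}$, the general element of $\fn$ is
\[
\xi=\sum_{i\ge1}\la^{-i}\bigl(\xi_{2i-2}\,\sigma_3+\xi_{2i-1}E_{21}\bigr),\qquad \xi_j\in A .
\]
Give $\xi_j$ the weight $j+2$, and let $\cA'$ be the completed algebra of functions of~$\xi$.
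We tensor $\fL$ with the finite-dimensional quotients of~$\cA'$ and pass to the inverse limit. Then $\Phi=e^\xi$ makes sense.

For $f=kb\in kB$ consider the equation
\beq\label{dress}
D_f\Phi\cdot\Phi^{-1}-h_f+\Phi V_f\Phi^{-1}=b\Lambda
\eeq
for $D_f\xi$, $h_f$ and $V_f$, with values in $\fn$, $\fh_-$ and $\fL_+$ respectively.
The left-hand side is an $\cA'$-linear map of the unknowns, and it is invertible at $\xi=0$. So there is a unique solution,
and $D_f\xi$ and $h_f$ vanish at $\xi=0$. Equation~\eqref{dress} can be written as
\[
D_f-V_f=\Phi^{-1}\circ(D_f-b\Lambda-h_f)\circ\Phi .
\]
Take the commutator of two such operators, and recall that $B[\la^{-1}]\Lambda$ is abelian. We find that the triple
\[
[D_f,D_g]\,\xi,\qquad D_fh_g-D_gh_f,\qquad D_fV_g-D_gV_f-[V_f,V_g]
\]
solves~\eqref{dress} with zero right-hand side. So all three vanish.
The flows commute, the components $h^I$ of $h$ are conservation laws, and $V$ is flat.

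To first order in~$\xi$, we have $D_f\xi=[b\Lambda,\xi]$ modulo $B[\la^{-1}]\Lambda+\fL_+$.
On $\fL/B[\la^{-1}]\Lambda$ the operator $k=\ad\Lambda$ satisfies $kE_{21}=\sigma_3$ and $k\sigma_3=\la E_{21}$.
So this quotient is $\cO[k^{-1}]E_{21}$, the image of $\fL_+$ in it is $\cO E_{21}$, and $\xi=\sum_j\xi_jk^{-j-1}E_{21}$.
It follows that, to first order, $D_x\xi_j=\xi_{j+1}$ and $D_f\xi_0=f(D_x)\xi_0$.

Give $\la$, $E_{12}$, $E_{21}$ the weights $2$, $1$, $-1$. Then $\xi$ has total weight zero.
The product of $B$ differs from that of $A[\la]$ by terms of positive even weight.
Hence $D_f$, $h_f$, $V_f$ differ by terms of higher weight, of the same parity, from the solution for the graded algebra $A[\la]$.
The latter is obtained from the solution for $\CC[\la]$ by extension of scalars.

It remains to identify the scalar graded case. By homogeneity $V_x=\Lambda+qE_{21}$, and the linear terms of~\eqref{dress} give $q=\xi_0$.
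So the flows are homogeneous Lax flows of the operator $\p_x^2-q$. These are the KdV flows~\cite{DS}, with $u=-6q$.
Write $h_x=\sum_{i\ge1}h_i\la^{-i}\Lambda$. When the derivatives of $q$ vanish, \eqref{dress} says that $\Lambda+h_x$ is conjugate to~$V_x$. Taking squares gives
\[
1+\sum_{i\ge1}h_i\la^{-i}=\sqrt{1+4q/\la}.
\]
Thus $h_i$ contains $q^i$ with a nonzero coefficient. Over~$A$, no nonzero combination of the $n$ components of $h_i$ is therefore a total derivative,
and c) follows from Lemma~\ref{lem-cons}. Finally, we identify $\cA'$ with~$\cA$ by means of $u=-6\xi_0$ and its derivatives along the graded flow~$D_x$.
\end{prf}

We define $\KdV(B,Q)$ to be the reciprocal transform~\eqref{recip} of~$D^B$, written as a hierarchy.
Expanding the flat connection in the new coframe gives its zero-curvature representation. This proves Theorem~\ref{thm1}(a).

\section{First-order deformations and the classification}\label{section4}
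In this section we prove Theorem~\ref{thm1}(b).

Let $h^I$ be conservation laws of KdV, homogeneous of weight $|I|$, that form a basis modulo exact forms. Put
\[
X^Q_f=\sum_{I,J}Q^J_I\,h^I_f\,\p_J .
\]
We say that $Q$ has weight~$d$ if $Q^J_I=0$ unless $|I|+|J|=d$.

\begin{lem}\label{lem-key}
Let $d>0$ be even. Let $X_f$ be derivations of~$\cA$ of weight $|f|+d$, linear in~$f$, such that
\[
[\p_f,X_g]=[\p_g,X_f],\qquad X_f\fm\subset\fm^2 .
\]
Then $X_f=[\p_f,Y]+X_f^Q$ for a unique derivation~$Y$ and a unique matrix~$Q$, both of weight~$d$.
\end{lem}
\begin{prf}
We call such families cocycles, and we call $[\p_f,Y]$ a coboundary. Adding $dF$ to some $h^I$ changes $X^Q$ by a coboundary,
because $[\p_f,F\p_J]=(\p_fF)\p_J$. So we may assume that the $h^I$ are the forms $\psi^{\phi,j}$ of Lemma~\ref{lem-cons}, with the linear part removed when $j\ge1$.

{\it Step 1: the leading symbol.}
There is a unique derivation $Y_0$ with $Y_0u=0$ and $[\p_x,Y_0]=X_x$. The cocycle $X_f-[\p_f,Y_0]$ vanishes for $f=k$, so it consists of evolutionary fields.
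It has no linear part. We call it the reduced form of~$X$.

Let $N\ge2$ be the least length occurring in the reduced form. In this length $\delta_fX_g=\delta_gX_f$.
The operator $\delta_{k^3}$ is multiplication by the nonzero polynomial $\sum_ik_i^3-(\sum_ik_i)^3$. Hence
\[
X_f=\delta_fG,\qquad G=X_{k^3}/\delta_{k^3}.
\]
We call $G$ the leading symbol. It is a symmetric rational function of degree $d-2(N-1)$, and $\delta_fG$ is a polynomial for every~$f$.
If $G$ is a polynomial, we raise~$N$ by subtracting the coboundary of the field with symbol~$G$.

{\it Step 2: three families of cocycles.}
Consider the cocycle $h_f\p_g$, and put $\zeta=\p_x^{-1}h_x$. For it $Y_0u_j=\zeta\p_gu_j-\p_x^j(\zeta\p_gu)$, an expression from which $\zeta$ cancels.
Since $h_f\p_g=[\p_f,\zeta\p_g]$, the reduced form is the commutator of $\p_f$ with the nonlocal evolutionary field $\zeta\p_gu$.
So the leading symbol is the lowest symbol of $\zeta\p_gu$. We get two families.
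\begin{itemize}
\item[(i)] If $h=\psi^{\phi,0}$ and $g=ak^{d-1}$, then $N=2$ and
\[
G=\frac{\phi(v_1)\,av_2\,k_2^{d-1}}{k_1}+(1\leftrightarrow2).
\]
\item[(ii)] If $h$ has weight $2j+1\ge3$ and $g=ak^{d-2j-1}$, then $N=3$. By~\eqref{resKdV}, the residue of~$G$ along $k_2+k_3=0$, at the point $(k,l,-l)$,
is a nonzero multiple of $av_1\,\phi(v_2v_3)\,k^{d-2j-1}l^{2j-2}$.
\end{itemize}
The third family consists of coboundaries. For $\gamma\in A$ let $Y_\gamma$ be the evolutionary field with linear part $\gamma u_d$
and with the symbol $\gamma v_1v_2\,y(k_1,k_2)$ in length two, where
\[
y(k_1,k_2)=\frac{(k_1+k_2)^d-k_1^d-k_2^d}{3k_1k_2}.
\]
This polynomial is chosen so that the commutator of $u_3+uu_1$ with $Y_\gamma$ vanishes in lengths one and two.
By Step~1 the same holds for every $[\p_f,Y_\gamma]$. In length three, $[\p_{k^3},Y_\gamma]$ has the symbol $\gamma v_1v_2v_3$ times
\[
\sum_{\{i,j\}}\Bigl((k_i+k_j)\,y(k_i+k_j,k_m)-(k_1+k_2+k_3)\,y(k_i,k_j)\Bigr),\qquad\{i,j,m\}=\{1,2,3\}.
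\]
At $(1,1,-1)$ this sum is
\beq\label{polar}
2y(2,-1)-y(1,1)-2y(1,-1)=\frac{2^d}3-\frac{2^d-2}3-\frac43=-\frac23\ne0 .
\eeq

{\it Step 3: removal of the poles.}
Let $N\ge4$ and put $k_0=-\sum_{i\geq 1}k_i$. A polar divisor of~$G$ has dimension $N-1$, and all odd power sums of $k_0,\dots,k_N$ vanish on it.
Since $[(N+1)/2]<N-1$, \eqref{pairs} shows that $G$ has no poles.

Let $N=2$. Then $G=P/\bigl(k_1k_2(k_1+k_2)\bigr)$, with $P$ a polynomial of odd degree $d+1$, and $\delta_{ak}P$ vanishes on the three lines.
On the line $(k,-k)$ this gives $P=\pi(v_1v_2)k^{d+1}$ with $\pi\in\End(A)$. Symmetry of~$P$ forces $\pi=0$, as $d+1$ is odd.
On the line $(0,k)$ it gives $P=\pi(v_1)v_2k^{d+1}$. Since $\End(A)=A^*\otimes A$, this pole is removed by a unique combination of the cocycles~(i).
By symmetry the pole at $k_2=0$ disappears too.

Let $N=3$. Then $G=P/\bigl((k_1+k_2)(k_1+k_3)(k_2+k_3)\bigr)$, with $P$ of degree $d-1$.
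On the plane $(k,l,-l)$ the symbol $P$ is killed by
\[
\delta_{ak^j}=k^j(a_{(1)}-a)+l^j(a_{(2)}-a_{(3)}),\qquad j=1,3 .
\]
So it is killed by $a_{(1)}-a$ and by $a_{(2)}-a_{(3)}$ separately, and
\[
P(k,l,-l)=v_1\,\pi(k,l)(v_2v_3),\qquad \pi\in\End(A)[k,l].
\]
Symmetry in the arguments $2,3$ shows that $\pi$ is even in~$l$. Symmetry in the arguments $1,2$ gives
$v_1\pi(k,k)(v_2v_3)=v_2\pi(k,k)(v_1v_3)$. Taking $v_2=v_3=1$, we see that $\pi(k,k)$ is multiplication by an element of $Ak^{d-1}$.
By~\eqref{polar}, we can make $\pi(k,k)=0$ by subtracting $[\p_f,Y_\gamma]$ for a unique~$\gamma$.

Now $\pi$ is divisible by $k^2-l^2$. The residue of~$G$ along $k_2+k_3=0$ is therefore a polynomial of degree $d-3$, even in~$l$.
It is removed by a unique combination of the cocycles~(ii). By symmetry $G$ then has no poles.

In each case we can raise~$N$. The degree of $G$ eventually becomes negative, and then $G=0$. This proves existence.

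{\it Step 4: uniqueness.}
Suppose that $[\p_f,Y]+X^Q_f=0$. After passing to the reduced form of $X^Q$, we may assume that $Y$ is evolutionary.
Its linear part commutes with~$A$, so $Y=Y_\gamma+Y'$ with $Y'$ of length at least two.
In length two, the poles show that the cocycles~(i) do not occur, and then $Y'$ has no term of length two.
In length three, the value of $P$ at $(1,1,-1)$ shows that $\gamma=0$. The residues then show that the cocycles~(ii) do not occur.
So $Q=0$, and $Y'=0$ because $\delta_{k^3}$ is injective.
\end{prf}

\begin{prp}\label{prp-class}
Let $D^B$ be a system with conservation laws $h^I$ satisfying {\rm a)} and {\rm c)} of Proposition~\ref{prp-model}.
Let $D$ be a system with the same linear parts. Then there are a unique matrix~$Q$ and a unique automorphism that takes $D$ to the reciprocal transform $D^{B,Q}$ of~$D^B$.
\end{prp}
\begin{prf}
Suppose that, for some $Q$ and some even $d>0$, all the differences $D_f-D_f^{B,Q}$ have weights at least $|f|+d$. This holds for $d=2$.
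Their components $X_f$ of weight $|f|+d$ satisfy the hypotheses of Lemma~\ref{lem-key}.
So $X_f=[\p_f,Y]-X_f^{Q'}$, where $X^{Q'}$ is formed with the leading terms of the~$h^I$.

The linear part of~$Y$ commutes with the linear parts of all~$\p_f$, so its symbol is $\gamma k^d$ with $\gamma\in A$.
By adding terms of higher weight to~$Y$, we make its linear part equal to multiplication by $\gamma k^d$ in~$\cO$.
Then $e^YD_fe^{-Y}$ has the same linear part as~$D_f$. Modulo weights greater than $|f|+d$ we have
\[
e^YD_fe^{-Y}\equiv D_f-[\p_f,Y],\qquad D_f^{B,Q+Q'}\equiv D^{B,Q}_f-X^{Q'}_f .
\]
So these two systems agree up to relative weight~$d$. Letting $d\to\infty$ proves existence.

Suppose that an automorphism $e^Y$ takes $D^{B,Q}$ to $D^{B,Q'}$. At the lowest weight in which $Y$ or $Q-Q'$ is nonzero, we would contradict the uniqueness in Lemma~\ref{lem-key}.
\end{prf}

Theorem~\ref{thm1}(b) follows from Lemmas~\ref{lem-lead} and~\ref{lem-curve} and Propositions~\ref{prp-model} and~\ref{prp-class}.

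\section{Hierarchies having a tau-structure}\label{section5}
In this section we define the action of~$\GG$ and prove Theorem~\ref{thm2}.

For a system, a tau-structure is a symmetric bilinear family $\Omega_{f,g}\in\fm$, of even weights, such that the forms
\[
d\zeta_f:=\sum_I\Omega_{f,I}\,dt^I
\]
are closed, and $\Omega_{x,ak}=\eta(a,u)+\text{terms of higher weight}$, with $\eta$ nondegenerate.
It gives a tau-structure in the sense of Section~\ref{Sect1} when we take the functions $\Omega_{x,ak}$ and their $D_x$-derivatives as coordinates.

The expression $D_{bk}\Omega_{x,ak}$ is symmetric in $a,b$. In the lowest weight this gives $\eta(a,bu_1)=\eta(b,au_1)$.
So $\eta(a,b)=\ell(ab)$ with $\ell=\eta(1,\cdot)$. The relations $D_x\Omega_{x,g}=D_g\Omega_{x,x}$ and $D_x\Omega_{f,g}=D_f\Omega_{x,g}$
then show that the leading term of $\Omega$ is the tau-structure of KdV,
\[
\Omega^{\KdV}_{a\chi_p,b\chi_q}=\ell\bigl(ab\,\Omega_{pq}(u)\bigr).
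\]

Let $\HH_+=A[[z]]$ and $\HH_-=z^{-1}A[z^{-1}]$. We identify $\ft$ with $\HH_+$ by $a\chi_s\leftrightarrow az^s$.
Define the closed $\HH$-valued form~$\theta$ by
\[
\theta_f\equiv f \pmod{\HH_-},\qquad \varpi(\theta,g)=d\zeta_g\quad(g\in\HH_+).
\]
The symmetry of $\Omega$ says that $\varpi(\theta_f,\theta_g)=0$.
For $U\in\GG$, the $\HH_+$-component of $U\theta$ is a closed coframe, and the $\HH_-$-component defines a new $\Omega$ in this coframe.
It is symmetric because $U$ is symplectic. This is the action of~$\GG$.

Every $U$ factors uniquely as $U_+U_Q$, where $U_+$ preserves $\HH_+$ and $\HH_-$, and $U_Q$ is the identity on~$\HH_+$.
The factor $U_+$ is a triangular change of times. The factor $U_Q$ is the reciprocal transformation with the laws $d\zeta_I$ and a symmetric matrix~$Q$.
In particular the action preserves the leading terms.

The rescaling of Section~\ref{section2} replaces $\ell$ by $\ell(H\,\cdot)$. It acts on $\HH$ by the symplectic isomorphism $az^s\mapsto H^saz^s$,
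which fixes~$1$ and preserves degrees. So it suffices to prove Theorem~\ref{thm2} for $H=1$.

The first lemma shows that a tau-structure defines a connection on the dispersion curve.
For $r\in\cO$ and a bilinear form $\omega$ we write $r\cdot\omega=\omega(r\,\cdot\,,\cdot)$.

\begin{lem}\label{lem-conn}
Let a hierarchy with dispersion curve~$B$ have a tau-structure, and label its flows by their linear parts.
Then $\cO$ has a unique derivation $\nabla$ such that $\nabla k=1$, $\nabla B\subset kB$, and
\beq\label{nabla}
3k^2\res d\zeta_g=\nabla g\cdot\res d\zeta_{k^3}\qquad\text{for all } g\in k^3B .
\eeq
\end{lem}
\begin{prf}
Let $f,g\in k^3B$. The linear part of $\Omega_{g,I}$ is that of $\Omega_{x,x}$ composed with $g\rho_I/k^2$, and $g/k^2$ is regular.
So $\res d\zeta_g$ is defined. It equals $W_g(k,-k)$, where $W_g$ is the symbol of $\Omega_{x,g}$ in length two.
Also, the linear part of $\Omega_{x,g}$ is $O(k^2)$. Put $s=k_1+k_2$, and let $W_{f,g}$ be the symbol of $\Omega_{f,g}$ in length two.
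The identity $D_f\Omega_{x,g}=\p_x\Omega_{f,g}=D_g\Omega_{x,f}$ gives
\beq\label{two}
f_{[2]}W_g\equiv sW_{f,g}\equiv g_{[2]}W_f\pmod{s^2}.
\eeq

We localize $\CC[[k_1,k_2]]$ at the prime~$(s)$, and put $G=W_{k^3}/(k_1^2-k_1k_2+k_2^2)$. By~\eqref{two},
\beq\label{twob}
g_{[2]}G\equiv sW_g,\qquad f_{[2]}g_{[2]}G\equiv0\pmod{s^2}.
\eeq
For $r\in\cO$ put $\bar r=r_{(1)}-r^-_{(2)}$, where $r^-(k)=r(-k)$. Thus $\bar k=s$, and $\bar g=g_{[2]}$ for odd~$g$.
For $b\in B$ we have $(k^3b)_{[2]}=k_1^3\,\bar b+(k_1^3+k_2^3)b_{(2)}$. So the operators $\bar r$ and the operators $g_{[2]}$, $g\in k^3B$, generate the same ideal.
By~\eqref{twob}, $\bar rG$ is divisible by~$s$, and $\bar r\,\bar r'G$ is divisible by~$s^2$.

Call a bilinear form over $\CC((k))$ balanced if $\omega(bv_1,v_2)=\omega(v_1,bv_2)$ for all $b\in B$.
We have just shown that $G|_{s=0}$ and $(\bar rG/s)|_{s=0}$ are balanced.
The first of them is nondegenerate, since $3k^2G|_{s=0}=\ell(v_1v_2)+O(k^2)$.
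An operator commuting with~$B$ is multiplication by an element of $\cO[k^{-1}]$. So there is a unique $\nabla r\in\cO[k^{-1}]$ with
\[
(\bar rG/s)\big|_{s=0}=\nabla r\cdot G\big|_{s=0}.
\]
The identity $\overline{rr'}=r_{(1)}\bar r'+r'^{\,-}_{(2)}\bar r$ gives the Leibniz rule. On $\CC[[k]]$ we get $\nabla=d/dk$,
and~\eqref{nabla} follows from~\eqref{twob}.

Finally, let $g=k^3b$ with $b=a+O(\la)$. The form $\res d\zeta_g$ is even in~$k$, and by~\eqref{resKdV} it equals $\ell(av_1v_2)+O(k^2)$.
So~\eqref{nabla} gives $\nabla(k^3b)\in3k^2b+k^4B$, that is, $\nabla b\in kB$. Uniqueness holds because~\eqref{nabla} determines $\nabla$ on $k^3B$.
\end{prf}

An operator $K$ of degree~$m$ on~$\HH$ has the form $K(az^s)=K(s)a\,z^{s+m}$ with $K(s)\in\End(A)$. We write $\ad K=[z^{-1},K]$.

\begin{lem}\label{lem-poly}
Let $K$ have degree~$m$, and suppose that $\ad^rK$ preserves $\HH_+$ for all $r\ge0$.
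Then $K(s)$ is a polynomial in~$s$ of degree at most~$m$. In particular $K=0$ if $m<0$.
\end{lem}
\begin{prf}
The operator $\ad K$ has degree $m-1$ and corresponds to $K(s)-K(s-1)$. So it suffices to treat $m<0$.
Then the $r$-th difference of $K(s)$ vanishes at $s=0$ and at $s=r$. By induction on~$r$ we get $K(-r)=K(r)=0$.
\end{prf}

The {\it constant locus} of a system is the zero locus of all the~$D_f$. For a hierarchy it is given by $u_1=u_2=\dots=0$.
It is preserved by automorphisms and by reciprocal transformations, and exact forms vanish on it.
On the constant locus the image of~$\theta$ is the graph of~$\Omega$, a family of Lagrangian subspaces of~$\HH$.
For KdV this family is
\beq\label{TA}
T^A_u=e^{-u/z}\HH_+ .
\eeq

\begin{prfn}{Theorem~\ref{thm2}}
{\it Step 1: the curve.} By Lemma~\ref{lem-conn}, $\p_\la=\nabla/2k$ is a derivation of~$B$ with $\p_\la\la=1$. The Taylor map
\[
b\mapsto\sum_{j\ge0}\frac{\la^j}{j!}\,\bigl(\p_\la^jb \bmod\la\bigr)
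\]
is an isomorphism from~$B$ to the product $A[[\la]]$, and it takes $\nabla$ to $d/dk$. We use it to make a linear Miura transformation
and a change of times fixing~$x$. After this the linear part of $D_f$ is that of $\p_f$, and~\eqref{nabla} holds with $\nabla g=g'$.

{\it Step 2: the flows.} Apply Proposition~\ref{prp-class}, taking for $D^B$ the KdV system and for $h^I$ its laws $d\zeta_I$.
We may then assume that our flows $\tilde D$ are dual to the coframe
\[
d\tilde t^J=dt^J+\sum_IQ^J_I\,d\zeta_I
\]
in the de Rham complex of KdV. We do not yet know that $Q$ is symmetric.
The linear part of the automorphism used here is multiplication by an element of $A[[\la]]$, so~\eqref{nabla} still holds.

Let $\tilde\Omega$ and $d\tilde\zeta_g$ belong to the given tau-structure. By Lemma~\ref{lem-cons},
\beq\label{Mg}
d\tilde\zeta_g=d\zeta_{\mathsf{M}g}+dF_g ,
\eeq
where $\mathsf{M}=1+\mathsf{M}_1+\mathsf{M}_2+\cdots$ acts on $\HH_+$ with $\mathsf{M}_m$ of degree~$m$, and $F_g$ has odd weights greater than~$|g|$.
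Take residues in~\eqref{Mg} and use~\eqref{resKdV} and~\eqref{nabla}. For $g\in k^3A[[k^2]]$ we obtain
\[
(\mathsf{M}g)'=\Bigl(1+\sum_{m\ge1}3^m\gamma_mk^{2m}\Bigr)g',
\]
with $\gamma_m\in A$ independent of~$g$. Since $\chi_s'=3^sk^{2s}/(2s-1)!!$, this means that
\beq\label{Ms}
\mathsf{M}_m(s)=\gamma_m\,(2s+1)(2s+3)\cdots(2s+2m-1),\qquad s\ge1 .
\eeq

{\it Step 3: the transformation is symplectic.}
Let $U$ be the linear operator on~$\HH$ such that $U\theta$ has the components $d\tilde t^J$ and $d\zeta_{\mathsf{M}g}$.
It is the identity on~$\HH_+$, and its adjoint $U^*$ with respect to~$\varpi$ equals $\mathsf{M}$ on~$\HH_+$.
So the self-adjoint operator $K=U^*U=1+K_1+K_2+\cdots$ also equals $\mathsf{M}$ on~$\HH_+$.

On the constant locus the forms $dF_g$ vanish. Hence $UT^A_u$ is the graph of $\tilde\Omega$, which is Lagrangian.
It follows that $K$ preserves $T_u^A$. Taking $u=c\cdot1$ and expanding $e^{c/z}Ke^{-c/z}$ in~$c$, we see that Lemma~\ref{lem-poly} applies to each~$K_m$.
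So $K_m(s)$ is a polynomial, and it is given by~\eqref{Ms} for all~$s$.

Self-adjointness means that $K_m(-1-m-s)=(-1)^mK_m(s)^\dagger$. The product in~\eqref{Ms} vanishes at $s=-\frac12$ but not at $s=-m-\frac12$.
Therefore $\gamma_m=0$ for all~$m$. Thus $K=1$, and $U$ lies in~$\GG$.

The system $U\cdot\KdV$ has the flows $\tilde D$. By~\eqref{Mg}, its tau-structure differs from $\tilde\Omega_{f,g}$ by $\tilde D_fF_g$,
which is therefore symmetric in $f,g$. So the form $\sum_IF_I\,d\tilde t^I$ is closed. Its weights are even and positive, so it equals $dF$ by Lemma~\ref{lem-cons}.
The two tau-structures differ by $\tilde D_f\tilde D_gF$, that is, by a normal Miura transformation.
Composing $U$ with the inverse of the changes of times made above, we get the required element of~$\GG$. It fixes~$1$, because these changes fix~$x$.

{\it Step 4: uniqueness.} Let $U=U_+U_Q$ fix~$1$. In $U\cdot\KdV$ the flow with label~$f$ has the linear part $U_+^{-1}f$, and $\nabla=d/dk$ by~\eqref{resKdV}.
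So the relabelling of Step~1 is $U_+^{-1}$. The derivation $\nabla$ is preserved by normal Miura transformations,
since they change $d\zeta_g$ by exact forms. Hence $U_+$ is determined by the equivalence class. Then $Q$ is determined by Proposition~\ref{prp-class}.
\end{prfn}

\section{Deformations of principal hierarchies}\label{section6}
In this section we prove Theorem~\ref{thm3} and its corollaries, and give examples.

Let $M$, $p$, $v$ and $A$ be as in Section~\ref{Sect1}. Let $S(v;z)=1+\sum_{m\ge1}S_m(v)z^{-m}$ be the solution of
\[
z\,dS=dv\cdot S,\qquad S(0;z)=1 .
\]
It satisfies $S(v;-z)^\dagger S(v;z)=1$. The principal hierarchy is $\p v/\p t^{\al,m}=(S_me_\al)\cdot v_x$, with $S_0=1$.
Any other calibration differs from this one by a constant triangular recombination of the flows.
Since $S_me_\al=e_\al v^m/m!+O(v^{m+1})$, the deformations of the principal hierarchy have the form~\eqref{hier}.

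The graph of the genus zero tau-structure $\Omega^{[0]}(v)$ is
\[
T^M_v=S(v;z)^{-1}\HH_+
\]
(see~\cite{G2}). As the unit $e$ is flat, $T^M_{v+ce}=e^{-c/z}T^M_v$.
The dispersionless limit of $\KdV_H$ corresponds to the family~\eqref{TA}, for every~$H$.
So $U\cdot\KdV_H$ is a deformation of the principal hierarchy of~$M$ if and only if
\beq\label{family}
UT^A_u=T^M_{v(u)}
\eeq
for a change of coordinates $v=u+O(u^2)$.

We now consider operators on $\HH$ whose homogeneous components have degrees bounded below. Call such an operator $K$ {\it tangent} if
\[
e^{u/z}Ke^{-u/z}-a(u)z^{-1}\ \text{ preserves }\HH_+
\]
for some $A$-valued series $a(u)$. This says that $K$ moves the family $T^A_u$ into itself to first order, along the vector field $-a(u)$.

\begin{lem}\label{lem-tangent}
The tangent operators are the series~\eqref{micro}. The subgroup of $\GG$ that preserves the family $T^A_u$ is $\exp\fg_A$.
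\end{lem}
\begin{prf}
Put $\mathsf l=z^2\p_z$. Then $[z^{-1},\mathsf l]=1$ and $e^{u/z}\,\mathsf l\,e^{-u/z}=\mathsf l+u$, and the operators $\mathsf l$ and $\mathsf l z^{-1}$ preserve~$\HH_+$.
So $\mathsf lK$ is tangent if $K$ is. Differentiating in~$u$ along the unit shows that $\ad K$ is tangent.
Adjoints and commutators of tangent operators are tangent. So are their homogeneous components, by a simultaneous rescaling of $u$ and~$z$.

Let $K$ be tangent and homogeneous. A tangent operator of degree at most~$-2$ preserves~$\HH_+$. Hence $\ad^NK=0$ for large~$N$, by Lemma~\ref{lem-poly}.
Taylor's formula gives
\[
K=\sum_r\mathsf l^rK^{(r)},\qquad K^{(r)}=\sum_i\frac{(-1)^i}{r!\,i!}\,\mathsf l^i\ad^{r+i}K .
\]
Each $K^{(r)}$ is tangent and commutes with~$z$, so it has the form $z^j\Delta$. Now
\[
e^{u/z}z^j\Delta e^{-u/z}=\sum_i\frac{z^{j-i}}{i!}\,[u,[u,\dots[u,\Delta]\dots]]\qquad(i\text{ commutators}).
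\]
An operator on~$A$ is a multiplication if and only if it commutes with~$A$. So $z^j\Delta\neq0$ is tangent if and only if $j\ge-1$ and $\Delta$ has order at most $j+1$.

An element of $\fg_A$ induces a vector field that vanishes to second order at $u=0$, and its exponential covers the flow of this field.
Conversely, if $U\in\GG$ preserves the family, then the lowest component of $U-1$ lies in~$\fg_A$. Induction on the degree gives $U\in\exp\fg_A$.
\end{prf}

\begin{prfn}{Theorem~\ref{thm3}}
Suppose that $M$ has an $R$-matrix. The series $\Psi e^{u/z}$ and $SR$ solve the same equation and agree at $u=0$, so they are equal.
Therefore $T^M_{v(u)}=RT^A_u$. So $R\cdot\KdV_H$ is a deformation of the principal hierarchy for every invertible~$H$.

Conversely, let a nondegenerate deformation with a tau-structure be given. By Theorem~\ref{thm2}, \eqref{family} holds for some $U\in\GG$.
Since $e^{c/z}$ preserves the family $T^M_v$, the infinitesimally symplectic operator $W=U^{-1}z^{-1}U$ is tangent.
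Write $W=z^{-1}+W_j+\cdots$, where $W_j$ has degree $j\ge0$.

By Lemma~\ref{lem-tangent} and the relation $[z^{-1},\mathsf l^{r+1}]=(r+1)\mathsf l^r$, there is a tangent operator~$Y$ of degree $j+1$ with $[z^{-1},Y]=W_j$.
Replacing $Y$ by $(Y-Y^*)/2$, we may assume that $Y\in\fg_A$. If we replace $U$ by $Ue^{-Y}$, then~\eqref{family} still holds for a new $v(u)$,
and $W_j$ disappears. In the limit $j\to\infty$ the operator $U$ commutes with~$z$, so it is multiplication by a symplectic series $R(z)$.
By~\eqref{family}, the operator $\Psi=SRe^{-u/z}$ preserves~$\HH_+$. It commutes with~$z$, so it is a power series in~$z$,
and it satisfies the conditions of Definition~\ref{def-R}. This proves~(a).

By Lemma~\ref{lem-tangent}, the solutions $U\in\GG$ of~\eqref{family} form the coset $R\exp\fg_A$.
By Theorem~\ref{thm2}, the equivalence classes of deformations with dispersion~$H$ correspond bijectively to the elements of this coset that fix~$1$.
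This set is nonempty, so it is a principal homogeneous space for the stabilizer of~$1$ in $\exp\fg_A$. This proves~(b).
\end{prfn}

\begin{prfn}{Corollary~\ref{cor1}}
Put $z=0$ in the equation for~$\Psi$. We find that multiplication by a tangent vector $X$ is conjugate, by $\Psi(u;0)$, to multiplication by $du(X)$ in~$A$.
So $du$ is an isomorphism of algebras from $T_vM$ to~$A$. If $A$ is not semisimple, the determinant of the trace form of $T_vM$ vanishes to all orders at~$p$.
Then $M$ is not generically semisimple. This proves~a).

Let $A$ be local, and let $u$ lie in its maximal ideal. Then $u^n=0$, so $T^M_{v(u)}=Re^{-u/z}\HH_+$ lies between $z^n\HH_+$ and $z^{-n}\HH_+$.
It defines an algebraic map to a finite-dimensional Grassmannian. Hence the functions $\Omega^{[0]}_{\al,0;\beta,0}$ are rational in~$u$.
Adding $c\cdot1$ to $u$ adds $c\eta_{\al\beta}$ to them, so they are rational on all of~$A$.
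Up to constants these functions are the second derivatives of the potential, and the flat coordinates are among them. This proves~b).
\end{prfn}

\begin{prfn}{Corollary~\ref{cor2}}
For $A=\CC$ we have $R=1$. By Lemma~\ref{lem-tangent}, an element of $\fg_\CC$ of degree~$m$ is a polynomial $Y(s)$ of degree at most $m+1$ with
$Y(-1-m-s)=(-1)^{m+1}Y(s)$. A basis is formed by the even derivatives
\[
l_{m,2j}=\Pi_m^{(2j)}(s),\quad 0\le j\le\Bigl[\frac{m+1}2\Bigr],\qquad \Pi_m(s)=\prod_{r=0}^m\Bigl(s+r+\frac12\Bigr).
\]
By the formula for $l_m(\nu)$ in~\cite[Section~5]{LRYZ}, the Virasoro-like operator $L_{m,2j}$ of~\cite{LYZZ} is a nonzero multiple of the quantization of $l_{m,2j}$.
Since $\Pi_m(0)\ne0$, we can subtract a multiple of $l_{m,0}$ from each $l_{m,2j}$, $j\ge1$, to get an element $\bar l_{m,2j}$ vanishing at $s=0$.
These elements form a basis of $\{Y\in\fg_\CC\mid Y(1)=0\}$.

The Virasoro-like hierarchy is defined by $\exp(\sum_{j\geq1}a_{m,2j}L_{m,2j})Z$. By Theorem~\ref{thm3} it is equivalent to $e^{Y({\bf a})}\cdot\KdV$ for a unique
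$Y({\bf a})\in\fg_\CC$ with $Y({\bf a})(1)=0$. All our constructions respect the weight filtration.
So the components of $Y({\bf a})$ of degree at most~$m$ depend only on the hierarchy up to relative weight~$2m$.

The equation $\p_sZ_L=LZ_L$ for $\log Z_L$ is the Hamilton--Jacobi equation of the corresponding infinitesimal symplectic transformation, plus a term linear in the~$\Omega_{IJ}$.
That term is an infinitesimal normal Miura transformation. Also, $L_{m,0}$ acts trivially, by the Virasoro constraints.
Hence a change of $a_{m,2j}$ does not affect the components of $Y({\bf a})$ of degree less than~$m$, and it adds a proportional nonzero multiple of $\bar l_{m,2j}$ in degree~$m$.
The map ${\bf a}\mapsto Y({\bf a})$ is therefore triangular and bijective.
\end{prfn}

Let us illustrate the phenomena that have no semisimple counterpart.

\begin{emp}
{\bf Singular curves.} \quad Let $A=\CC[y]/(y^2)$, and let $B_m=\CC[[\la]][y]/(y^2-\la^m)$ for $m\ge1$.
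These curves are smooth for $m=1$, nodal for $m=2$ and cuspidal for $m=3$. By Theorem~\ref{thm1} they give pairwise inequivalent two-component hierarchies.
The flow with label~$ky$ has the linear part
\[
u^1_t=\p_x^{2m+1}u^2,\qquad u^2_t=\p_xu^1 ,
\]
which for $m=1$ is that of the Kaup--Boussinesq system. By Theorem~\ref{thm2}, no $\KdV(B_m,Q)$ has a tau-structure, because $B_m$ is reduced and $A[[\la]]$ is not.
\end{emp}

\begin{emp}
{\bf Additional parameters.} \quad For semisimple $A$, every differential operator on~$A$ is a multiplication,
and $\fg_A$ is the sum of $n$ copies of the algebra $\fg_\CC$ of Virasoro-like operators.
For $A=\CC[y]/(y^2)$, the operator $y\mapsto y$, $1\mapsto0$ has order one, and the operator $y\mapsto1$, $1\mapsto0$ has order two.
Both occur in~\eqref{micro}. So in general the deformations are not exhausted by Virasoro-like operators with coefficients in~$A$.
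\end{emp}

\begin{emp}
{\bf The quintic threefold.} \quad The even quantum cohomology of the quintic is a local algebra at every point.
Its Yukawa coupling is a nonconstant periodic function of the flat K\"ahler coordinate, so it is not algebraic.
By Corollary~\ref{cor1}, the principal hierarchy has no nondegenerate integrable deformation with a tau-structure at any point.
\end{emp}

\begin{rmk}\label{rmk-deg}
Nondegeneracy is a real restriction. For the hierarchy of topological type the dispersion is the quantum Euler class $\eta^{\al\beta}e_\al e_\beta$,
which is invertible exactly at the semisimple points. So our theorems do not classify the hierarchies of non-semisimple Gromov--Witten theories.
Corollary~\ref{cor1} shows that on a caustic, and for the quintic, this degeneracy is shared by every integrable deformation with a tau-structure.
\end{rmk}

\end{document}
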